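\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{A Sharp Threshold for Regular Closedness of the Connectedness Locus for Pairs of Affine Maps on $\mathbb{R}^d$}
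\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Bandt's conjecture, on the density of interior points in a connectedness locus, for the iterated function systems $\{Tx,Tx+b\}$ on $\R^d$. In every dimension the answer changes at $|\det T|=1/3$. Above this value, each point of the locus is a limit of interior points, subject to a sign condition at the real eigenvalues if there are any. Below it, the locus has measure zero. The part below the threshold is non-empty for every $d\geq4$, so the conjecture is false in these dimensions. The proof uses entropy and Fourier analysis in place of the planar method of traps.
\end{abstract}
\tableofcontents

\section{Introduction}
Let $T$ be an invertible linear map of $\R^d$ with spectral radius less than one, and let $b\in\R^d$. The iterated function system $\{Tx,Tx+b\}$ has the attractor
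$$
\Lambda=\Big\{\sum_{n\geq0}a_nT^nb: a_n\in\{0,1\}\Big\}.
$$
After restricting to the span of $\Lambda$, we may assume that $b$ is a cyclic vector. The pair $(T,b)$ is then determined, up to linear conjugacy, by the characteristic polynomial $P$ of $T$. Our parameter space is therefore the set $\Par_d$ of monic real polynomials of degree $d$ with all roots in $\{0<|z|<1\}$, an open subset of $\R^d$. We write $\Delta(P)=|P(0)|=|\det T|$.

\begin{definition}
The {\it connectedness locus} is $\LL_d=\{P\in\Par_d:\Lambda\text{ is connected}\}$.
\end{definition}

The locus is described by the zeros of the power series in
$$
\B=\Big\{1+\sum_{n\geq1}a_nx^n:a_n\in\{-1,0,1\}\Big\}.
$$
Call $f\in\B$ a {\it witness} for $P$ if $f/P$ is holomorphic in the unit disk.

\begin{lemma}[{\cite[Lemma~2.3 and Proposition~2.4]{SS}}]
A parameter belongs to $\LL_d$ if and only if it has a witness. Every parameter with $\Delta\geq1/2$ belongs to $\LL_d$.
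\end{lemma}

The region $\Delta\geq1/2$ is known as the trivial part. In the other direction, \cite[Theorem~2]{BBBP} gives
\begin{equation}\label{eq:jensen}
\Delta(P)\geq(1+1/d)^{-d/2}(1+d)^{-1/2}\qquad\text{for all }P\in\LL_d.
\end{equation}

For $d=2$, the parameters with non-real roots give the set $\M$ of Barnsley and Harrington \cite{BH}, and those with real roots give the set $\N$ of Shmerkin and Solomyak \cite{SS}. Bandt \cite{Bandt} conjectured that away from the real axis $\M$ is regular closed, meaning that it equals the closure of its interior. Put differently, a connected attractor can always be perturbed into one that stays connected under all further small perturbations. Solomyak and Xu \cite{SX} proved this near the imaginary axis, and Calegari, Koch and Walker \cite{CKW} proved it in full by their method of traps. Rosler \cite{Rosler} carried the method over to $\N$, and obtained regular closedness away from the diagonal up to possible isolated points. Other planar families were treated by Himeki and Ishii \cite{HI} and recently by Espigul\'e \cite{Esp}.

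A trap relies on two paths that are forced to cross, and this cannot happen in dimension three or more. Rosler points out that the loci have higher dimensional analogs, but we know of no result on the density of their interior outside the trivial part. Here we treat all dimensions by one method. The deciding factor turns out to be volume: regular closedness holds in the plane because the bound \eqref{eq:jensen} exceeds $1/3$ when $d=2$.

Section \ref{sec:results} states the results and Section \ref{sec:notation} fixes notation. Section \ref{sec:overview} outlines the method, whose two halves occupy Sections \ref{sec:saturated} and \ref{sec:interior}. Section \ref{sec:extend} deals with multiple zeros, and Section \ref{sec:below} with the parameters below the threshold. Open problems and the proofs of three auxiliary lemmas are collected at the end.

\section{Summary of the Results}\label{sec:results}
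Interiors and closures are taken in $\Par_d$. A real zero of even order may disappear when a power series is perturbed, so, following \cite{Rosler}, we single out the parameters for which this causes no difficulty.

\begin{definition}
$\LL_d'$ is the set of $P\in\LL_d$ with a witness that changes sign at every real root of $P$ of odd multiplicity.
\end{definition}

The condition is empty when $P$ has no real roots. Our main result is the following.

\begin{theorem}[Above the threshold]\label{thm:above}
For every $d$,
$$
\LL_d'\cap\{\Delta>1/3\}\subseteq\overline{\LL_d^\circ}.
$$
\end{theorem}

The behavior on the other side of $1/3$ is the opposite.

\begin{theorem}[Below the threshold]\label{thm:below}
For every $d$, the set $\LL_d\cap\{\Delta<1/3\}$ has Lebesgue measure zero. In particular, $\LL_d^\circ\subseteq\{\Delta>1/3\}$.
\end{theorem}

For non-real eigenvalues, which is the setting of Bandt's conjecture, the two theorems identify the closure of the interior exactly.

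\begin{corollary}
Within the open set of parameters without real roots,
$$
\overline{\LL_d^\circ}=\overline{\LL_d\cap\{\Delta>1/3\}}.
$$
\end{corollary}

By \eqref{eq:jensen}, $\Delta>0.38$ on $\LL_2$. Theorem \ref{thm:above} thus contains the theorem of \cite{CKW} and the sign-change theorem of \cite[Section~6.1]{Rosler}. From dimension four on, the conjecture fails, and it cannot be repaired by discarding degenerate sets like the real axis or the diagonal. By an {\it analytic hypersurface} we mean the zero set of a non-zero real analytic function on a connected open set.

\begin{theorem}\label{thm:failure}
For every $d\geq4$, the set $\LL_d'\setminus\overline{\LL_d^\circ}$ is non-empty and cannot be covered by countably many analytic hypersurfaces. For even $d\geq6$, the same holds for its subset of parameters without real roots.
\end{theorem}

Lastly, when there is one real eigenvalue, an argument of Rosler removes the sign condition up to isolated points.

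\begin{theorem}\label{thm:isolated}
Suppose that $P\in\LL_d$ has exactly one real root, counted with multiplicity, and that $\Delta(P)>1/3$. Then either $P\in\overline{\LL_d^\circ}$ or $P$ is isolated in $\LL_d$.
\end{theorem}

We do not decide whether the sign condition can be removed in general, nor whether $\LL_3$ reaches the threshold. See Section \ref{sec:questions}.

\section{Notation and Preliminaries}\label{sec:notation}
The three lemmas in this section are proved in Section \ref{sec:aux}.

\subsection{Root Coordinates}
Suppose $P\in\Par_d$ has distinct roots. Let $\lambda_1,\dots,\lambda_s$ be its real roots together with its roots in the upper half plane. Put $\K_j=\R$ or $\C$ accordingly, and $d_j=\dim_\R\K_j$. The vector $\lambda=(\lambda_j)$ lies in the $d$-dimensional real space
$$
E=\K_1\times\dots\times\K_s
$$
and is a real analytic local coordinate on $\Par_d$. We refer to $\lambda$ itself as a parameter.

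Elements of $E$ are multiplied coordinatewise, and $f(\lambda)$ stands for $(f(\lambda_j))_j$. Multiplication by $z\in E$ scales volume by $\Delta(z)=\prod_j|z_j|^{d_j}$, which is consistent with the earlier notation. For $J\subseteq\{1,\dots,s\}$, let $E_J$ be the corresponding coordinate subspace and $z_J$ the projection of $z$ to it.

The set $\B$ is compact under locally uniform convergence in the disk. A {\it cylinder} is a subset of $\B$ obtained by prescribing an initial segment of coefficients. A parameter $\lambda$ is {\it simple} if every $\lambda_j$ is a simple zero of one series $f\in\B$.

\begin{lemma}\label{lem:zeros}
Let $\lambda^0$ be simple, with $f$ as above. On every small enough cylinder $\CC$ containing $f$ there is a continuous map $g\mapsto\lambda(g)\in E$, with $\lambda(f)=\lambda^0$, such that each $\lambda_j(g)$ is a simple zero of $g$. Fix $g\in\CC$ and put $\lambda=\lambda(g)$. If $a=\pm1$ and $g+ax^N\in\CC$, then, as $N\to\infty$,
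\begin{equation}\label{eq:move}
\lambda_j(g+ax^N)=\lambda_j-\frac{a\lambda_j^N}{g'(\lambda_j)}+O(N|\lambda_j|^{2N}).
\end{equation}
\end{lemma}

For every large $N$, at least one sign $a$ satisfies $g+ax^N\in\CC$.

\subsection{A Random Power Series}
An integer $k\geq2$ is {\it admissible} for $\lambda$ if $3^{k-1}\Delta(\lambda)^k>1$ and the $k$-th powers of the $d$ roots are distinct and have modulus less than $1/4$. This is an open condition on $\lambda$. When $\Delta(\lambda)>1/3$, every large prime is admissible. We write
$$
\theta=\lambda^k,\qquad\delta=\Delta(\theta),\qquad\delta_J=\prod_{j\in J}|\theta_j|^{d_j}.
$$
Multiplication by $\theta$ has $d$ distinct eigenvalues, so its only invariant real subspaces are the $E_J$.

Let $A_0,A_1,\dots$ be independent and uniformly distributed among the $3^{k-1}$ polynomials $a_1x+\dots+a_{k-1}x^{k-1}$ with $a_i\in\{-1,0,1\}$, and let $\sigma$ be the shift of this sequence. Define
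$$
F(x)=\sum_{n\geq0}A_n(x)x^{kn},\qquad\text{so that}\qquad F=A_0+x^k(F\circ\sigma).
$$
Composition with $\sigma$ always refers to the random sequence. The exponents divisible by $k$ are left free for later use.

Let $\FF_n$ be the $\sigma$-algebra generated by $A_0,\dots,A_{n-1}$ and $F(\lambda)$. It is also generated by $A_0,\dots,A_{n-1}$ and $F(\lambda)\circ\sigma^n$. Put $M_n=\E[F'(\lambda)\mid\FF_n]$. By the product rule, $F'(\lambda)-\theta^nF'(\lambda)\circ\sigma^n$ is $\FF_n$-measurable, and therefore
\begin{equation}\label{eq:mart}
F'(\lambda)-M_n=\theta^n\,\big(F'(\lambda)-M_0\big)\circ\sigma^n.
\end{equation}

For a tuple $r=(r_1,\dots,r_s)$ of non-negative integers, consider the jet
$$
X_r(\lambda)=\big(F^{(i)}(\lambda_j)\big)_{1\leq j\leq s,\ 0\leq i<r_j}\ \in\ V_r=\prod_j\K_j^{r_j}.
$$
Multiplication by $x^k$ induces a linear map $S$ of $V_r$. Its $j$-th block is triangular with diagonal entries $\theta_j$. For $X=X_r(\lambda)$ we have
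\begin{equation}\label{eq:self}
X=(\text{a function of }A_0,\dots,A_{n-1})+S^n(X\circ\sigma^n).
\end{equation}
We denote Shannon entropy by $H$, mutual information by $I(\cdot\,;\cdot)$, and the integer part in each real coordinate by $\fl{\cdot}$. Set $H_N(X)=H(\fl{S^{-N}X})$. The next lemma is a form of the projection entropy formula of Feng and Hu \cite{FH}.

\begin{lemma}\label{lem:entropy}
For $X=X_r(\lambda)$, we have $H_N(X)/N\to I(A_0;X)$.
\end{lemma}

The values of $\theta^{-N}F(\lambda)$ meet $O(\delta^{-N})$ unit cubes. For admissible $k$ this gives
\begin{equation}\label{eq:super}
I(A_0;F(\lambda))\leq\log(1/\delta)<H(A_0).
\end{equation}

\begin{lemma}\label{lem:baire}
Fix $k$, and let $\CC$ be as in Lemma \ref{lem:zeros}. There is $g\in\CC$ with the following property. For every $r$ and every bounded random variable $Z$ with $\E[Z\mid X_r(\lambda(g))]=0$, we have $\E[Z\mid X_r(\lambda(\tilde g))]\to0$ in $L^2$ as $\tilde g\to g$.
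\end{lemma}

\section{Overview of the Method}\label{sec:overview}
We certify interior points by a covering criterion, versions of which appear in \cite{IJK,SX} and \cite[Section~4]{SS}.

\begin{lemma}\label{lem:cover}
Let $g_0\in\B$ be a polynomial of degree less than $n_0$, let $B\subset E$ be an open ball, and let $L\geq1$. Suppose that
$$
-\lambda^{-n_0}g_0(\lambda)\in B\qquad\text{and}\qquad\overline B\subseteq\bigcup_G\big(G(\lambda)+\lambda^LB\big),
$$
where $G$ runs over the polynomials of degree less than $L$ with coefficients in $\{-1,0,1\}$. Then $\lambda\in\LL_d^\circ$.
\end{lemma}
\begin{proof}
Iterating the inclusion expresses each point of $B$ as $\sum_{i\geq0}G_i(\lambda)\lambda^{Li}$. For the point $-\lambda^{-n_0}g_0(\lambda)$, this produces the witness $g_0+x^{n_0}\sum_iG_ix^{Li}$. Since $\overline B$ is compact, both hypotheses persist under small changes of $\lambda$.
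\end{proof}

In the papers just cited, the coverings are constructed explicitly in particular regions. We show that they exist close to every parameter of the following kind.

\begin{definition}\label{def:sat}
A parameter $\lambda$ is {\it saturated} if, for some admissible $k$:
\begin{enumerate}
\item $H_N(F(\lambda))=N\log(1/\delta)+o(N)$.
\item The conditional covariance matrix $\Sigma$ of $F'(\lambda)$ given $F(\lambda)$ is almost surely positive definite.
\end{enumerate}
\end{definition}

The first condition says that $F(\lambda)$ fills space in the sense of entropy. The second says that series with a common value at $\lambda$ move apart in all directions when $\lambda$ varies.

In Section \ref{sec:saturated} we find saturated parameters {\it inside} $\LL_d$. A statement about almost every parameter would not suffice, as we do not yet know that $\LL_d$ has positive measure near the given point. When the roots are real, transcendental and of distinct moduli, the first condition follows from the dimension results of Rapaport and Ren \cite{RR} (see also \cite{Rap}), which build on Hochman's work \cite{Hoc}. We also need complex roots and the second condition, and we obtain both conditions from a Baire category argument.

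In Section \ref{sec:interior} we show that, near a saturated parameter, the smoothed laws of certain random polynomials converge uniformly, on average over the parameter. Using a smoothing kernel supported in a ball where the limit is positive then gives the covering. The convergence comes from a high moment estimate on narrow frequency bands. Two ideas in that section are borrowed. Splitting the exponents by residue classes, so that the law becomes a convolution, is taken from the theory of Bernoulli convolutions \cite{Sol,Shm}. Applying the central limit theorem scale by scale to a sum of many copies is in the spirit of \cite{Hoc}.

\section{Finding Saturated Parameters}\label{sec:saturated}
\begin{theorem}\label{thm:sat}
Every simple parameter with $\Delta>1/3$ is a limit of parameters that are both simple and saturated.
\end{theorem}

Take an arbitrarily small cylinder $\CC$ as in Lemma \ref{lem:zeros}, and a $k$ that is admissible on all of $\lambda(\CC)$. Let $g\in\CC$ be given by Lemma \ref{lem:baire}. We prove that the simple parameter $\lambda=\lambda(g)$ is saturated.

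By \eqref{eq:super}, $A_0$ is not a function of $F(\lambda)$. (Here and below, ``a function of'' means almost surely equal to a measurable function of.) On the other hand, the Taylor series of $F$ at $\lambda_j$ determines $A_0$. So for each $j$ there is a least $r_j\geq1$ such that $F^{(r_j)}(\lambda_j)$ is not a function of $F(\lambda)$. Put
$$
X=X_r(\lambda),\qquad W=\big(F^{(r_j)}(\lambda_j)\big)_j\in E.
$$
Then $X$ and $F(\lambda)$ are functions of each other, and no $W_j$ is a function of $X$. We embed $E$ in $V_r$ as the coordinates of highest order $r_j-1$. On this subspace, $S$ acts as multiplication by $\theta$.

\subsection{Asymptotic Translation Invariance}
A {\it test function} is a $1$-Lipschitz map $\phi:V_r\to[-1,1]$. For $e\in E$ and a random variable $0\leq Z\leq1$, let
$$
\ell_N(e,Z)=\sup_\phi\Big|\E\big[Z\big(\phi(S^{-N}X+e)-\phi(S^{-N}X)\big)\big]\Big|.
$$

\begin{lemma}\label{lem:defect}
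The limit $\ell(e)=\lim_N\ell_N(e,1)$ exists, and $\ell_N(e,Z)\to\ell(e)\,\E Z$.
\end{lemma}
\begin{proof}
The quantity $\ell_N(e,Z)$ is subadditive and positively homogeneous in $Z$. Suppose $Z$ is the indicator of a particular value of $(A_0,\dots,A_{n-1})$. Translates of test functions are test functions, so \eqref{eq:self} gives $\ell_N(e,Z)=\ell_{N-n}(e,1)\,\E Z$. Summing over the values shows that $\ell_N(e,1)$ is non-increasing. It also shows that
$$
\limsup_N\ell_N(e,Z)\leq\ell(e)\,\E Z
$$
whenever $Z$ depends on finitely many $A_n$. This extends to all $Z$ by approximation in $L^1$. The matching lower bound follows from $\ell_N(e,Z)\geq\ell_N(e,1)-\ell_N(e,1-Z)$.
\end{proof}

\begin{lemma}\label{lem:invariant}
$\ell(e)=0$ for every $e\in E$.
\end{lemma}
\begin{proof}
The function $\ell$ is even, subadditive and Lipschitz, so its zero set $\Gamma$ is a closed subgroup of $E$. If $\phi$ is a test function, then so is a fixed multiple of $\phi\circ S^{\pm1}$, and
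$$
\phi(S^{-N}X+\theta^{\pm1}e)=(\phi\circ S^{\pm1})(S^{-N\mp1}X+e).
$$
Hence $\theta\Gamma=\Gamma$. Near the origin, $\Gamma$ coincides with its largest linear subspace, which is preserved by $\theta^{\pm1}$. Since $\theta^ne\to0$ for every $e$, all of $\Gamma$ lies in this subspace. Thus $\Gamma=E_J$ for some $J$, and it suffices to find, for each $j$, an element of $\Gamma$ with non-zero $j$-th coordinate.

Choose $a=\pm1$ such that $g+ax^{kN}\in\CC$ for infinitely many $N$, and restrict to these $N$. By \eqref{eq:move}, $\lambda(g+ax^{kN})=\lambda+\tau$, where
$$
\tau=\theta^N(t+o(1)),\qquad t=-a/g'(\lambda).
$$
Let $L_N$ be the linear map of $V_r$ which, in the $j$-th block, replaces $y_i$ by $y_i-\tau_jy_{i+1}$ for $i<r_j-1$ and keeps the last coordinate. Taylor's formula gives $L_NX_r(\lambda+\tau)=X+\tau W$, up to a uniform error $O(|\tau_j|^2)$ in the $j$-th block. On that block $S^{-N}$ has norm $O(N^{r_j}|\theta_j|^{-N})$. Therefore
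$$
S^{-N}L_NX_r(\lambda+\tau)=S^{-N}X+tW+o(1)
$$
uniformly. The left side is a function of $X_r(\lambda+\tau)$. By the choice of $g$, every bounded $Z$ with $\E[Z\mid X]=0$ satisfies
\begin{equation}\label{eq:blind}
\sup_\phi\big|\E[Z\,\phi(S^{-N}X+tW)]\big|\to0.
\end{equation}

Consider two copies of $W$ that are conditionally independent given $X$. As $W_j$ is not a function of $X$, the support of their joint law contains a point $(w,w')$ with $w_j\neq w'_j$. For $\epsilon>0$, let $\Omega=\{|W-w|<\epsilon\}$ and $\Omega'=\{|W-w'|<\epsilon\}$. The random variables
$$
Z_1=1_\Omega\,\PP(\Omega'\mid X),\qquad Z_2=1_{\Omega'}\,\PP(\Omega\mid X)
$$
have the same conditional expectation $Y=\PP(\Omega\mid X)\PP(\Omega'\mid X)$, and $\E Y>0$. For every test function,
$$
\big|\E[Z_1\phi(S^{-N}X+tW)]-\E[Y\phi(S^{-N}X+tw)]\big|\leq|t|\epsilon\,\E Y,
$$
and likewise with $Z_2$ and $w'$. Applying \eqref{eq:blind} to $Z_1-Z_2$, we get
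$$
\ell_N\big(t(w-w'),Y\big)\leq2|t|\epsilon\,\E Y+o(1).
$$
By Lemma \ref{lem:defect}, $\ell(t(w-w'))\leq2|t|\epsilon$. Since $\epsilon$ is arbitrary, $t(w-w')\in\Gamma$. Its $j$-th coordinate is non-zero.
\end{proof}

\subsection{From Invariance to Saturation}
Let $\bar X$ be the image of $X$ in $V_r/E$, that is, the jet with each $r_j$ lowered by one.

\begin{lemma}\label{lem:gain}
$I(A_0;X)\geq I(A_0;\bar X)+\log(1/\delta)$.
\end{lemma}
\begin{proof}
Fix $R\geq1$. The $O(1)$ terms below are independent of $N$ and $R$. Let $Y=S^{-N-R}X$ and $Y^*=\fl{Y+u}$, where $u$ is an independent uniform point of the unit cube of $V_r$. Then $H(Y^*)=H_{N+R}(X)+O(1)$.

For every set $D$ of lattice points, the function $y\mapsto\PP(\fl{y+u}\in D)$ is Lipschitz, with a constant independent of $D$. So for each lattice vector $e\in E$, Lemma \ref{lem:invariant} shows that the total variation distance between $Y^*$ and $Y^*+e$ tends to $0$ as $N\to\infty$. Tile the lattice of $V_r$ by translates of a box in $E$ which has $\lceil|\theta_j|^{-R}\rceil$ points along each real coordinate of $\K_j$. Let $\Pi$ be the tile containing $Y^*$. The conditional law of $Y^*$ in its tile is asymptotically uniform, in mean total variation, and hence
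$$
\liminf_NH(Y^*\mid\Pi)\geq R\log(1/\delta).
$$

The tile $\Pi$ determines, up to bounded errors, both $S^RY=S^{-N}X$ and the image $\bar Y$ of $Y$ in $V_r/E$. By \eqref{eq:self}, $A_0,\dots,A_{N-1}$ determine $S^{-N}X$ up to a bounded error. Thus
\begin{align*}
H(\Pi)&\geq H_N(X)+H\big(\fl{\bar Y}\mid\fl{S^{-N}X}\big)-O(1)\\
&\geq H_N(X)+H\big(\fl{\bar Y}\mid A_0,\dots,A_{N-1}\big)-O(1)\\
&\geq H_N(X)+H_R(\bar X)-O(1).
\end{align*}
Adding the two estimates, we find that for all large $N$,
$$
H_{N+R}(X)-H_N(X)\geq H_R(\bar X)+R\log(1/\delta)-O(1).
$$
By Lemma \ref{lem:entropy}, the lower limit of the left side is at most $R\,I(A_0;X)$. Divide by $R$ and let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sat}]
We have $I(A_0;X)=I(A_0;F(\lambda))$. Lemma \ref{lem:gain} and \eqref{eq:super} therefore give
$$
I(A_0;F(\lambda))=\log(1/\delta),\qquad I(A_0;\bar X)=0.
$$
The first equality is condition 1 of Definition \ref{def:sat}. The second says that $\bar X$ is independent of $A_0$. If some $r_j$ were at least $2$, then $F(\lambda_j)$ would be a coordinate of $\bar X$, whereas $\E[F(\lambda_j)\mid A_0]=A_0(\lambda_j)$ is not constant. So every $r_j$ equals $1$, and no $F'(\lambda_j)$ is a function of $F(\lambda)$.

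Let $\mathcal R$ be the range of $\Sigma$. It is an $\FF_0$-measurable subspace which almost surely contains $F'(\lambda)-M_0$. Taking conditional expectations, it also contains $M_1-M_0$, and hence $F'(\lambda)-M_1$. By \eqref{eq:mart}, the conditional covariance of the last vector given $\FF_1$ has range $\theta(\mathcal R\circ\sigma)$. Therefore $\theta(\mathcal R\circ\sigma)\subseteq\mathcal R$. The dimensions of the two sides have the same law, so equality holds almost surely. It follows that $\mathcal R=\theta^n(\mathcal R\circ\sigma^n)$ for all $n$. By Kolmogorov's zero-one law, $\mathcal R$ is constant. It is then $\theta$-invariant, so $\mathcal R=E_J$ for some $J$. For $j\notin J$, the variable $F'(\lambda_j)$ would be a function of $F(\lambda)$. Hence $\mathcal R=E$, which is condition 2.
\end{proof}

\section{Interior Points near a Saturated Parameter}\label{sec:interior}
In this section $\lambda^*$ is a saturated parameter, $k$ is as in Definition \ref{def:sat}, and $\theta$, $\delta$, $\delta_J$, $\Sigma$, $\FF_n$, $M_n$ all refer to $\lambda^*$. Constants may depend on $\lambda^*$ and $k$.

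\subsection{Counting Resonant Tuples}
An {\it $m$-block} is a possible value of the polynomial $\sum_{n<m}A_n(x)x^{kn}$.

\begin{definition}
Let $q$ be even. The $m$-blocks $Q_1,\dots,Q_q$ are {\it $J$-resonant} if for all $j\in J$,
\begin{align}
\max_i|Q_i(\lambda_j^*)-Q_1(\lambda_j^*)|&\leq m^2|\theta_j|^m,\label{eq:res1}\\
\Big|\sum_{i=1}^q(-1)^iQ_i'(\lambda_j^*)\Big|&\leq m^2|\theta_j|^m.\label{eq:res2}
\end{align}
\end{definition}

The first condition in the definition of saturation makes the probability of \eqref{eq:res1} roughly $\delta_J^{(q-1)m}$. The second will let us gain one more factor $\delta_J^m$ from \eqref{eq:res2}.

\begin{lemma}\label{lem:count}
For every $\epsilon>0$ there is an even $q\geq2$ such that, for arbitrarily large $m$, some probability distribution $p$ on $m$-blocks has the following property. For every non-empty $J$, independent blocks $Q_1,\dots,Q_q$ with law $p$ are $J$-resonant with probability at most $e^{\epsilon m}\delta_J^{qm}$.
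\end{lemma}
\begin{proof}
Fix a small $\eta>0$. We choose constants $c$, $R$, $q$, $m$ in this order. First take $c>0$ with $\PP(\Sigma\geq c\,\mathrm{Id})>1-\eta$. By \eqref{eq:mart},
$$
M_{n+R}-M_n=\theta^n(M_R-M_0)\circ\sigma^n.
$$
Given $\FF_n$, the vector $(M_R-M_0)\circ\sigma^n$ has mean zero, is bounded independently of $R$, and has covariance $\Sigma\circ\sigma^n+O(4^{-R})$. Call $l\geq0$ a {\it good time} if $\Sigma\circ\sigma^{lR}\geq c\,\mathrm{Id}$.

Take $q$ independent copies $F^1,\dots,F^q$ of $F$, and let $\GG_l$ be generated by their $\sigma$-algebras $\FF_{lR}$. Put $b_l=1$ if $l$ is good for at least half of the copies, and $b_l=0$ otherwise. This variable is $\GG_l$-measurable. For a fixed $z\in E$, define
$$
Z_l=q^{-1/2}\Big(\theta^{-lR}\Big(\sum_i(-1)^iM^i_{lR}-z\Big)\Big)_J.
$$
Then $Z_{l+1}=\theta^{-R}(Z_l+\gamma_l)$, where, given $\GG_l$, the vector $\gamma_l$ is $q^{-1/2}$ times a sum of $q$ independent, centered, uniformly bounded vectors. As $|Z_l|\leq|\gamma_l|+|Z_{l+1}|/2$, we have
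\begin{equation}\label{eq:weight}
e^{-|Z_{l+1}|}\leq e^{-|Z_l|}\exp\big(|\gamma_l|-\tfrac12|\theta^{-R}(Z_l+\gamma_l)|\big).
\end{equation}
By Hoeffding's inequality, $\E[e^{2|\gamma_l|}\mid\GG_l]$ is bounded independently of $R$ and $q$.

Suppose $b_l=1$ and $R$ is large. The conditional covariance of $\gamma_l$ then lies between $(c/4)\mathrm{Id}$ and a constant multiple of $\mathrm{Id}$. A centered Gaussian vector $\gamma$ in $E_J$ with such a covariance has density $O_c(e^{-|\cdot|})$, so
$$
\sup_{y\in E_J}\E\exp\big(|\gamma|-\tfrac12|\theta^{-R}(y+\gamma)|\big)\leq C\delta_J^R,
$$
with $C$ independent of $R$. For fixed $R$, the integrands are equicontinuous in $\gamma$ and dominated by $e^{|\gamma|}$, which is uniformly integrable by the Hoeffding bound. The central limit theorem holds uniformly for sums of bounded independent vectors. So once $q$ is large in terms of $R$, the same estimate holds for $\gamma_l$, with $2C$ in place of $C$. In both cases $b_l=0$ and $b_l=1$, \eqref{eq:weight} now gives
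$$
\E[e^{-|Z_{l+1}|}\mid\GG_l]\leq C_1\delta_J^{Rb_l}e^{-|Z_l|},
$$
with $C_1$ independent of $R$, $q$ and $z$. Fix $R$ large, with $C_1\leq e^{\eta R}$, and then fix $q$. For $m=LR$, iteration yields
\begin{equation}\label{eq:supermart}
\E\big[e^{-|Z_L|}\,\delta_J^{-R(b_0+\dots+b_{L-1})}\mid\GG_0\big]\leq e^{\eta m}.
\end{equation}

Call a unit lattice cube {\it light} if it contains $\theta^{-m}F(\lambda^*)$ with probability at most $e^{\eta m/q}\delta^m$. There are at most $e^{-\eta m/q}\delta^{-m}$ other cubes. If their total probability is $v$, then
$$
H_m(F(\lambda^*))\leq m\log(1/\delta)-v\eta m/q+O(1),
$$
so saturation forces $v\to0$ as $m\to\infty$. Call $F$ {\it typical} if $\theta^{-m}F(\lambda^*)$ lies in a light cube and at most $2\eta L$ of the times $l<L$ are not good. By the ergodic theorem, the probability of this tends to $1$. Let $p$ be the law of the initial $m$-block of $F$, conditioned on $F$ being typical.

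We bound the probability that all $q$ copies are typical and their initial blocks $Q_i$ are $J$-resonant. Note that $Q_i(\lambda^*_j)-F^i(\lambda_j^*)$ and $Q_i'(\lambda_j^*)-(M_m^i)_j$ are both $O(m|\theta_j|^m)$. If all copies are typical, then $b_0+\dots+b_{L-1}\geq(1-4\eta)L$. For large $m$, \eqref{eq:res2} implies that $|Z_L|\leq1$ for one of $O(m^{2d})$ fixed choices of $z$. By \eqref{eq:supermart}, conditionally on the values $F^i(\lambda^*)$, the probability that all copies are typical and \eqref{eq:res2} holds is
$$
O\big(m^{2d}e^{\eta m}\delta_J^{(1-4\eta)m}\big).
$$
Next, given $F^1(\lambda^*)$, condition \eqref{eq:res1} confines each of the other $q-1$ points $\theta^{-m}F^i(\lambda^*)$ to $O(m^{2d}(\delta_J/\delta)^m)$ cubes. The light ones among them have total probability $O(m^{2d}e^{\eta m/q}\delta_J^m)$. Multiplying, we obtain the bound
$$
m^{O(q)}e^{2\eta m}\delta^{-4\eta m}\delta_J^{qm}.
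$$
Conditioning on typicality costs a factor of at most $2^q$. The lemma follows when $\eta$ is small and $m$ is a large multiple of $R$.
\end{proof}

\subsection{Uniform Convergence of Densities}
Fix $\epsilon>0$ so small that
\begin{equation}\label{eq:eps}
|\theta_j|^{6d\epsilon}\geq1/2\qquad\text{for all }j.
\end{equation}
Take $q$, $m$, $p$ from Lemma \ref{lem:count}, with $m$ large in terms of $q$, and put $K=km$. Let $Q_0,Q_1,\dots$ have law $p$, let $\beta_0,\beta_1,\dots$ be uniform in $\{0,1\}$, and let all these variables be independent. Denote by $\mu_{n,N}^\lambda$ and $\nu_N^\lambda$ the laws of
$$
\sum_{n\leq i<N}Q_i(\lambda)\lambda^{Ki}\qquad\text{and}\qquad\sum_{0\leq i<mN}\beta_i\lambda^{ki}.
$$
The two sums use disjoint sets of exponents. Hence $\mu_{0,N}^\lambda*\nu_N^\lambda$ is the law of $G(\lambda)$, where $G$ is a random polynomial of degree less than $KN$ with coefficients in $\{-1,0,1\}$. The law of $G$ does not depend on $\lambda$. For a smooth, compactly supported probability density $\phi$ on $E$, define
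\begin{equation}\label{eq:hN}
h_N^\lambda(x)=\Delta(\lambda)^{-KN}\,\E\,\phi\big(\lambda^{-KN}(x-G(\lambda))\big).
\end{equation}
This is the convolution of $\mu_{0,N}^\lambda*\nu_N^\lambda$ with a rescaled copy of $\phi$.

\begin{theorem}\label{thm:uniform}
For every small enough ball $U$ centered at $\lambda^*$, there are continuous functions $h^\lambda$, defined for almost every $\lambda\in U$ and independent of $\phi$, such that for every $\phi$,
$$
\int_U\|h_N^\lambda-h^\lambda\|_\infty\,d\lambda\to0.
$$
\end{theorem}

We prepare the proof with a choice of $U$ and a frequency decomposition. Put $\eta=\epsilon/(dq)$, and note that $\eta\leq1/(2d)$. A {\it continuation} of an $m$-block $Q$ is a polynomial with coefficients in $\{-1,0,1\}$ that agrees with $Q$ modulo $x^K$. Passing to a continuation changes the value and the derivative at $\lambda_j^*$ by $O(m|\theta_j|^m)$. Since $m$ is large, we can take $U$ so small that the following hold for all $\lambda$ in the doubled ball $2U$:
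\begin{enumerate}
\item[(i)] $|\theta_j|^{1+\eta/2}\leq|\lambda_j|^k<1/4$ for all $j$.
\item[(ii)] Let $G_1,\dots,G_q$ be continuations of $q$ blocks. If the blocks violate \eqref{eq:res1} at $j$, then $\max_i|G_i(\lambda_j)-G_1(\lambda_j)|\geq|\theta_j|^m$. If they violate \eqref{eq:res2} at $j$, then $|\sum_i(-1)^iG_i'(\lambda_j)|\geq|\theta_j|^m$.
\end{enumerate}
Let $\chi\geq0$ be smooth, compactly supported in $2U$, and equal to $1$ on $U$.

Fourier transforms use the pairing $\langle\xi,x\rangle=\sum_j\operatorname{Re}(\xi_jx_j)$, for which multiplication by an element of $E$ is symmetric. Fix $\kappa>0$, small in terms of $m$ and $q$. On each $\K_j$, take a smooth partition of unity $1=\rho_0(\xi)+\sum_{l\geq1}\rho(2^{-l}\xi)$, where $\rho_0$ has compact support and $\rho$ is supported in $\{1/2\leq|\xi|\leq2\}$. Split $\rho$ into finitely many smooth pieces whose supports have diameter at most $\kappa$. Taking products over $j$ gives a partition of unity $1=\sum_\psi\hat\psi$ on $E$, in which each $\psi$ has the form
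$$
\psi(x)=\Xi\,\psi_0(\Xi_1x_1,\dots,\Xi_sx_s),\qquad\Xi_j\in\{1,2,4,\dots\},\qquad\Xi=\prod_j\Xi_j^{d_j},
$$
with $\psi_0$ in a finite set of Schwartz functions. If $\Xi_j>1$, then
\begin{equation}\label{eq:narrow}
|\xi_j|\geq\Xi_j/2\quad\text{and}\quad|\xi'_j/\xi_j-1|\leq2\kappa\qquad\text{for all }\xi,\xi'\in\operatorname{supp}\hat\psi.
\end{equation}

From now on, constants may depend on everything fixed so far and on $\phi$, but not on $\psi$, $n$, $N$ or $\lambda\in2U$. A quantity is {\it negligible} if it is $O(\Xi^{-t})$ for every $t$. Given $\psi$, let $n_j$ be the number of integers $n\geq1$ with $\Xi_j|\theta_j|^{mn}\geq\Xi^\eta$, and let $n^*=\max_jn_j$. Then
\begin{equation}\label{eq:nj}
|\theta_j|^{mn_j}\leq C\,\Xi^\eta/\Xi_j,\qquad4^{mn^*}\leq\Xi.
\end{equation}
When $n_j\geq1$ we have $|\theta_j|^{mn_j}\geq1/\Xi$, so (i) gives
\begin{equation}\label{eq:high}
\Xi_j|\lambda_j|^{Kn}\geq\Xi^{\eta/2}\qquad\text{if }n_j\geq1\text{ and }0\leq n\leq n_j.
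\end{equation}

\begin{lemma}\label{lem:moment}
If $N\geq n^*$, then $\displaystyle\int\chi(\lambda)\|\mu_{0,N}^\lambda*\psi\|_q^q\,d\lambda\leq C\,\Xi^{2\epsilon-1}$.
\end{lemma}
\begin{proof}
Let $I_n=\int\chi\|\mu_{n,N}^\lambda*\psi\|_q^q\,d\lambda$ and $J_n=\{j:n<n_j\}$. We claim that for $0\leq n<n^*$,
\begin{equation}\label{eq:step}
I_n\leq e^{\epsilon m}\delta_{J_n}^{qm}I_{n+1}+\text{a negligible term}.
\end{equation}
Write $z^{[i]}=z$ for even $i$ and $z^{[i]}=\bar z$ for odd $i$. Expanding the $q$-th power, we see that $I_n$ is the expectation, over independent blocks $Q_1,\dots,Q_q$ with law $p$, of
$$
\Theta=\int\chi(\lambda)\int_E\prod_{i=1}^q(\mu_{n+1,N}^\lambda*\psi)\big(x-\lambda^{Kn}Q_i(\lambda)\big)^{[i]}\,dx\,d\lambda.
$$
H\"older's inequality gives $|\Theta|\leq I_{n+1}$. By Lemma \ref{lem:count}, the claim follows once we show that $\Theta$ is negligible for tuples that are not $J_n$-resonant. Now $\Theta$ is an average, over continuations $G_i$ of the $Q_i$, of the integrals
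\begin{equation}\label{eq:osc}
\int\chi(\lambda)\int_E\prod_{i=1}^q\psi\big(x-\lambda^{Kn}G_i(\lambda)\big)^{[i]}\,dx\,d\lambda.
\end{equation}
We estimate these uniformly in the $G_i$.

Suppose first that \eqref{eq:res1} fails at some $j\in J_n$. By (ii) and \eqref{eq:high}, two of the translates in \eqref{eq:osc} are at distance at least $|\theta_j|^m\Xi^{\eta/2}/\Xi_j$ in the $j$-th coordinate. Since $\psi_0$ decays rapidly, \eqref{eq:osc} is negligible.

Suppose instead that \eqref{eq:res2} fails at some $j\in J_n$. Apply Fourier inversion to each factor, with frequencies $\xi^1,\dots,\xi^q$, integrate over $x$, and substitute $\zeta^i=\lambda^{Kn}\xi^i$. This turns \eqref{eq:osc} into
$$
\int_{\sum_i(-1)^i\zeta^i=0}\ \int a(\lambda,\zeta)\,e^{-2\pi\mathrm{i}\,\Phi(\lambda,\zeta)}\,d\lambda\,d\zeta,
$$
where
$$
\Phi=\sum_i(-1)^i\langle\zeta^i,G_i(\lambda)\rangle,\qquad
a=\chi(\lambda)\,\Delta(\lambda)^{-Kn(q-1)}\prod_i\hat\psi(\lambda^{-Kn}\zeta^i)^{[i]}.
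$$
Fix $\zeta$ for which $a(\cdot,\zeta)$ is not identically zero. By \eqref{eq:narrow} and \eqref{eq:high}, we have $|\zeta_j^1|\geq\Xi^{\eta/2}/2$ and $|\zeta_j^i/\zeta_j^1-1|\leq2\kappa$. As $\kappa$ is small, (ii) shows that everywhere on $2U$ the gradient of $\Phi$ with respect to $\lambda_j$ has length
$$
\Big|\sum_i(-1)^i\zeta_j^iG_i'(\lambda_j)\Big|\geq\tfrac12|\theta_j|^m|\zeta_j^1|.
$$
The $\lambda_j$-derivatives of $\Phi$ of each positive order are $O(|\zeta_j^1|)$. Since $n=O(\log\Xi)$, the $\lambda_j$-derivatives of $a$ of order $t$ are $O_t((1+n)^t\,\Xi^{C})$, with $C$ independent of $t$. Integrating by parts $t$ times in $\lambda_j$ bounds the inner integral by $O_t((1+n)^t\,\Xi^{C-t\eta/2})$. The relevant $\zeta$ lie in a set of volume $O(\Xi^{q-1})$, so \eqref{eq:osc} is again negligible. This proves \eqref{eq:step}.

By \eqref{eq:nj},
$$
e^{\epsilon mn^*}\leq\Xi^\epsilon,\qquad\prod_{n<n^*}\delta_{J_n}^{qm}=\prod_j|\theta_j|^{qd_jmn_j}\leq C\,\Xi^{dq\eta-q}=C\,\Xi^{\epsilon-q}.
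$$
Also $I_{n^*}\leq C\|\psi\|_q^q\leq C\,\Xi^{q-1}$. Iterating \eqref{eq:step} gives the lemma, since each of the $O(\log\Xi)$ negligible terms is multiplied by at most $\Xi^\epsilon$.
\end{proof}

Passing directly from $\|\cdot\|_q^q$ to $\|\cdot\|_\infty^q$ would cost a factor $\Xi$, slightly more than Lemma \ref{lem:moment} has gained. The measure $\nu_N^\lambda$ makes up the difference.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
We first show that for all $\psi$ and $N$,
\begin{equation}\label{eq:sup}
\int_U\|h_N^\lambda*\psi\|_\infty^q\,d\lambda\leq C\,\Xi^{-\epsilon}.
\end{equation}
We may assume that $\Xi$ is large. If $N<n^*$, then $\hat\phi(\lambda^{KN}\xi)$ is negligible on the support of $\hat\psi$, by \eqref{eq:narrow} and \eqref{eq:high}, and \eqref{eq:sup} follows.

Let $N\geq n^*$. Choose $j$ with $\Xi_j\geq\Xi^{1/d}$, so that $n_j\geq1$. By (i) and \eqref{eq:high}, two sums $\sum_i\beta_i\lambda_j^{ki}$ that differ in one of their first $mn_j$ digits are at distance at least $|\lambda_j|^{Kn_j}\geq\Xi^{\eta/2}/\Xi_j$. So, by \eqref{eq:eps} and \eqref{eq:nj}, every box with sides $1/\Xi_1,\dots,1/\Xi_s$ has $\nu_N^\lambda$-measure at most
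$$
2^{-mn_j}\leq|\theta_j|^{6d\epsilon mn_j}\leq C\,\Xi^{6d\epsilon(\eta-1/d)}\leq C\,\Xi^{-3\epsilon}.
$$
Let $\tilde\psi$ be a fixed Schwartz function, rescaled in the same way as $\psi_0$, whose Fourier transform equals $1$ on the support of $\hat\psi$. Then $\|\nu_N^\lambda*\tilde\psi\|_1\leq C$ and $\|\nu_N^\lambda*\tilde\psi\|_\infty\leq C\,\Xi^{1-3\epsilon}$. With $q'=q/(q-1)$, H\"older's inequality gives
$$
\|h_N^\lambda*\psi\|_\infty^q\leq\|\nu_N^\lambda*\tilde\psi\|_{q'}^q\,\|\mu_{0,N}^\lambda*\psi\|_q^q\leq C\,\Xi^{1-3\epsilon}\|\mu_{0,N}^\lambda*\psi\|_q^q.
$$
Now \eqref{eq:sup} follows from Lemma \ref{lem:moment}.

Let $\mu^\lambda$ be the law of $\sum_{i\geq0}Q_i(\lambda)\lambda^{Ki}+\sum_{i\geq0}\beta_i\lambda^{ki}$. For each $\psi$, we have $h_N^\lambda*\psi\to\mu^\lambda*\psi$ uniformly on $U\times E$, so \eqref{eq:sup} holds for $\mu^\lambda$ too. Because $\sum_\psi\Xi^{-\epsilon/q}<\infty$, the series $h^\lambda=\sum_\psi\mu^\lambda*\psi$ converges uniformly for almost every $\lambda\in U$. Finally, $h_N^\lambda=\sum_\psi h_N^\lambda*\psi$, and dominated convergence in the sum over $\psi$ completes the proof.
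\end{proof}

\subsection{Regular Closedness at Simple Parameters}
\begin{theorem}\label{thm:simple}
Every simple parameter with $\Delta>1/3$ lies in $\overline{\LL_d^\circ}$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:sat}, it suffices to consider a parameter $\lambda^*$ that is simple and saturated. Let $g\in\B$ have a simple zero at every $\lambda_j^*$, and let $U$ be an arbitrarily small ball as in Theorem \ref{thm:uniform}. By Lemma \ref{lem:zeros}, there is $n_0$ such that every series in $\B$ that agrees with $g$ modulo $x^{n_0}$ vanishes at some point of $\frac12U$. Let $g_0$ be the truncation of $g$ to degrees less than $n_0$, and put
$$
y(\lambda)=-\lambda^{-n_0}g_0(\lambda).
$$

We claim that $\int_Uh^\lambda(y(\lambda))\,d\lambda>0$. Take $\phi$ with $\phi(0)>0$. For every polynomial $G$ occurring in \eqref{eq:hN}, the series $g_0+x^{n_0}G$ vanishes at some $\lambda^G\in\frac12U$, and hence so does $y-G$. The derivatives of $y-G$ on $U$ are bounded independently of $N$ and $G$. Consider the set of $\lambda$ with
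$$
|\lambda_j-\lambda_j^G|\leq c|\lambda_j^G|^{KN}\qquad\text{for all }j.
$$
On this set $(\lambda_j/\lambda_j^G)^{KN}\to1$ uniformly as $N\to\infty$. So for a small constant $c$ and all large $N$, its points lie in $U$ and satisfy
$$
\Delta(\lambda)^{-KN}\phi\big(\lambda^{-KN}(y(\lambda)-G(\lambda))\big)\geq\tfrac12\phi(0)\,\Delta(\lambda^G)^{-KN}.
$$
Its volume is a fixed multiple of $\Delta(\lambda^G)^{KN}$. Averaging over $G$ shows that $\int_Uh_N^\lambda(y(\lambda))\,d\lambda$ stays bounded away from zero, and Theorem \ref{thm:uniform} gives the claim.

For each open ball $B\subset E$ with rational center and radius, fix a smooth density $\phi_B$ with compact support in $B$. By Theorem \ref{thm:uniform} and Fatou's lemma, almost every $\lambda\in U$ satisfies $\liminf_N\|h_N^\lambda-h^\lambda\|_\infty=0$ for all these densities at once. By the claim, we can choose such a $\lambda$ with $h^\lambda(y(\lambda))>0$. Since $h^\lambda$ is continuous, there is a rational ball $B$ containing $y(\lambda)$ with $h^\lambda>0$ on $\overline B$. Taking $\phi=\phi_B$, we find $N\geq1$ with $h_N^\lambda>0$ on $\overline B$. By \eqref{eq:hN}, this implies
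$$
\overline B\subseteq\bigcup_G\big(G(\lambda)+\lambda^{KN}B\big).
$$
Lemma \ref{lem:cover} shows that $\lambda\in\LL_d^\circ$.
\end{proof}

\section{Extending the Result to Multiple Zeros}\label{sec:extend}
\subsection{Witnesses that Change Sign}
\begin{proof}[Proof of Theorem \ref{thm:above}]
By Theorem \ref{thm:simple}, it is enough to approximate each $P\in\LL_d'$ by simple parameters. Let $f$ be a witness as in the definition of $\LL'_d$, and choose signs so that $f_N=f\pm x^N\in\B$. Let $z$ be a root of $P$.

For large $N$, the zeros of $f_N$ near $z$ are simple. Otherwise, along a subsequence, there are $z_N\to z$ with $f(z_N)=\mp z_N^N\neq0$ and $f'(z_N)/f(z_N)=N/z_N$. The first equation makes $|z_N-z|$ exponentially small, while the second makes it comparable to $1/N$.

Let $v$ and $v'\geq v$ be the multiplicities of $z$ in $P$ and in $f$. By Hurwitz's theorem, $f_N$ has $v'$ simple zeros tending to $z$. If $z$ is non-real, select $v$ of them and use their conjugates for $\bar z$. If $z$ is real, these $v'$ zeros form a conjugation-invariant set. It has a conjugation-invariant subset of size $v$ provided that $v$ is even or that one of the zeros is real. When $v$ is odd, so is $v'$, by the choice of $f$, and one of the zeros is real. The selected zeros are the roots of simple parameters converging to $P$.
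\end{proof}

\subsection{Parameters with One Real Root}
The next argument, which changes a single coefficient, is adapted from \cite[Section~6.2]{Rosler}.

\begin{proof}[Proof of Theorem \ref{thm:isolated}]
Suppose that $P$ is a limit of distinct $P_n\in\LL_d$. By Theorem \ref{thm:above}, it suffices to show that $P\in\overline{\LL_d'}$. After passing to a subsequence, witnesses $f_n$ of $P_n$ converge to a witness $f$ of $P$. Let $\gamma_n\to\gamma$ be the real roots. If $f$ changes sign at $\gamma$, we are done. Otherwise let $a=\pm1$ be its sign on a punctured neighborhood of $\gamma$, and put $c_N=-a\operatorname{sgn}(\gamma)^N$.

One series is a witness for only finitely many parameters near $P$, so we may assume that the $f_n$ are distinct. Along a subsequence, there are then $N_n\to\infty$ such that the coefficient of $x^{N_n}$ in $f_n$ differs from $c_{N_n}$. The series $g_n=f_n+c_{N_n}x^{N_n}$ belong to $\B$, converge to $f$, and satisfy $a\,g_n(\gamma_n)<0$. Hence $g_n$ changes sign at a point tending to $\gamma$. Hurwitz's theorem supplies zeros of $g_n$ tending to the non-real roots of $P$, with the right multiplicities. Together these zeros define parameters in $\LL_d'$ that converge to $P$.
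\end{proof}

\section{The Locus below the Threshold}\label{sec:below}
\begin{proof}[Proof of Theorem \ref{thm:below}]
Polynomials with a repeated root form a null set, so we may work in root coordinates. Fix positive integers $r_1,\dots,r_s$. Let $\mathcal Z$ be the set of pairs $(f,\lambda)$ such that $\Delta(\lambda)<1/3$ and each $\lambda_j$ is a zero of $f\in\B$ of order exactly $r_j$. A pair $(f,\lambda)\in\mathcal Z$ has a neighborhood $\CC\times D$, with $\CC$ a cylinder and $D=\prod_jD_j$ a product of balls, on which
$$
|g^{(r_j)}(z)-f^{(r_j)}(\lambda_j)|\leq\tfrac12|f^{(r_j)}(\lambda_j)|\qquad(g\in\CC,\ z\in D_j).
$$
We may also arrange that $\sup_{D_j}|z|<\rho_j<1$, for numbers $\rho_j$ with $\prod_j\rho_j^{d_j}<1/3$.

Let $(g,z)$ and $(\tilde g,\tilde z)$ be points of $\mathcal Z\cap(\CC\times D)$, where $g$ and $\tilde g$ agree modulo $x^N$. Then $g^{(r_j-1)}(z_j)=0$ and $g^{(r_j-1)}(\tilde z_j)=O(\rho_j^N)$, so $|z_j-\tilde z_j|=O(\rho_j^N)$. The projection of $\mathcal Z\cap(\CC\times D)$ to $D$ therefore has measure $O(3^N\prod_j\rho_j^{d_jN})$ for every $N$, and is null. Countably many such neighborhoods cover $\mathcal Z$, and there are countably many choices of the $r_j$.

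It follows that $\LL_d^\circ\subseteq\{\Delta\geq1/3\}$. As $\LL_d^\circ$ is open, the inequality is strict on it.
\end{proof}

\begin{lemma}\label{lem:analytic}
Let $\CC$ be as in Lemma \ref{lem:zeros}. Then $\lambda(\CC)$ cannot be covered by countably many analytic hypersurfaces.
\end{lemma}
\begin{proof}
Suppose it can. Each hypersurface is a countable union of compact sets. By Baire's theorem, after passing to a smaller cylinder, a single non-zero analytic function vanishes on $\lambda(\CC)$. Shrinking again, we may assume that it is defined on a product of open balls $D\supseteq\lambda(\CC)$ so small that each non-empty $J$ contains an index $j$ with $|z_j|>\max_{i\in J}|z_i|^2$ for all $z\in D$.

We reach a contradiction by showing, by induction on $|J|$, that an analytic function $\Psi$ on $D_J$ which vanishes on $\lambda(\CC)_J$ is zero. The case $J=\emptyset$ is trivial. Otherwise let $j$ be as above, let $g\in\CC$ and $\lambda=\lambda(g)$, and put $\rho=\max_{i\in J}|\lambda_i|$. By \eqref{eq:move},
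$$
d\Psi_{\lambda_J}\big((\lambda^N/g'(\lambda))_J\big)=O(N\rho^{2N}).
$$
The left side is a linear combination of the $N$-th powers of distinct roots, so the coefficients of the roots with modulus greater than $\rho^2$ vanish. Thus the first derivatives of $\Psi$ in the directions of $\K_j$ vanish on $\lambda(\CC)_J$. Applying this to the derivatives in turn, we see that $\Psi$ vanishes on $D_j\times\lambda(\CC)_{J\setminus\{j\}}$. Now fix the $j$-th variable and use the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:failure}]
By Theorem \ref{thm:below} and Lemma \ref{lem:analytic}, it suffices to exhibit a simple parameter with $\Delta<1/3$. For $d\geq4$, the series
$$
(1-x-x^2)\,\frac{1-2x^{d-1}}{1-x^{d-1}}=(1-x-x^2)\big(1-x^{d-1}-x^{2(d-1)}-\cdots\big)
$$
belongs to $\B$. It has simple zeros at $(\sqrt5-1)/2$ and at the $d-1$ solutions of $x^{d-1}=1/2$. The resulting parameter has
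$$
\Delta=\frac{\sqrt5-1}{4}=0.309\ldots<\frac13.
$$
For even $d\geq6$, use instead
$$
(1+x+x^2-x^3)\,\frac{1+2x^{d-2}}{1+x^{d-2}}\in\B.
$$
The cubic has one real root $t=1.839\ldots$ and two non-real roots with product $1/t$. Together with the solutions of $x^{d-2}=-1/2$, these two form a simple parameter without real roots, and $\Delta=1/(2t)<1/3$.
\end{proof}

\begin{remark}
For every $d\geq3$, Theorem \ref{thm:above} applies to parameters outside the trivial part. When $d\geq4$, the zeros of $(1-x-x^2)(1-x^{d-1}-x^{2(d-1)})$ in the disk form a simple parameter with $\Delta=0.381\ldots$. When $d=3$, omit the root $2^{-1/3}$ from the four dimensional example above, to get $\Delta=0.389\ldots$.
\end{remark}

\section{Further Questions}\label{sec:questions}
The inclusion $\LL_d'\subseteq\overline{\LL_d^\circ}$ holds for $d\leq2$ and fails for $d\geq4$. For $d=3$, the bound \eqref{eq:jensen} gives $\Delta>0.3247$, so the inclusion can fail only in a thin band. We expect that the locus does not meet this band.

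\begin{conjecture}
Every $P\in\LL_3$ satisfies $\Delta(P)>1/3$.
\end{conjecture}

A second question concerns the sign condition. When a witness has zeros of even order at several real roots, one perturbation has to move it in a prescribed direction at all of them. We do not know whether this obstruction produces points of $\LL_d\setminus\overline{\LL_d^\circ}$ with $\Delta>1/3$, or whether the isolated points allowed by Theorem \ref{thm:isolated} occur.

Finally, all our examples below the threshold have non-real roots. Can a series in $\B$ have {\it real} zeros whose product is less than $1/3$ in modulus? If not, Theorem \ref{thm:above} covers the parameters of $\LL_d'$ with only real roots in every dimension, apart from the level $\Delta=1/3$.

\section{Additional Proofs}\label{sec:aux}
\begin{proof}[Proof of Lemma \ref{lem:zeros}]
By Rouch\'e's theorem, each $g$ close to $f$ has exactly one zero, counted with multiplicity, in a fixed small disk about $\lambda_j^0$, and this zero depends continuously on $g$. By uniqueness it is real when $\lambda_j^0$ is real. The difference $\tau=\lambda_j(g+ax^N)-\lambda_j$ tends to zero and satisfies
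$$
g'(\lambda_j)\tau+O(|\tau|^2)+a(\lambda_j+\tau)^N=0.
$$
So $\tau$ is exponentially small, and $(\lambda_j+\tau)^N=\lambda_j^N(1+O(N|\tau|))$. Substituting this gives first $\tau=O(|\lambda_j|^N)$ and then \eqref{eq:move}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:entropy}]
By \eqref{eq:self}, $H(\fl{S^{-N}X}\mid A_0,\dots,A_{N-1})=O(1)$. The chain rule gives
$$
H_N(X)=\sum_{n<N}I\big(A_n;\fl{S^{-N}X}\mid A_0,\dots,A_{n-1}\big)+O(1).
$$
By \eqref{eq:self} and independence, the $n$-th term is an average of quantities $I(A_0;\mathcal D(X))$, where $\mathcal D(X)$ is the cell containing $X$ in a partition $\mathcal D$ of mesh $O(\|S^{N-n}\|)$. Each function $\PP(A_0=A\mid X)$ can be approximated in $L^1$ by uniformly continuous functions of $X$. Hence $\PP(A_0=A\mid\mathcal D(X))$ converges to it in $L^1$ as the mesh tends to zero, uniformly over $\mathcal D$. The $n$-th term therefore tends to $I(A_0;X)$ as $N-n\to\infty$, and the lemma follows by averaging.
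\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:baire}]
For real $Z\in L^2$, we have
$$
\big\|\E[Z\mid X_r(\lambda(g))]\big\|_2^2=\sup_\phi\E\big[2Z\phi(X_r(\lambda(g)))-\phi(X_r(\lambda(g)))^2\big],
$$
where $\phi$ runs over the bounded continuous functions. As a supremum of continuous functions of $g$, this is lower semicontinuous. It is therefore continuous at every point of a dense $G_\delta$ subset of $\CC$. Choose $g$ that is a point of continuity for all $r$ and all $Z$ in a countable dense subset of $L^2$. Conditional expectation is a contraction, so $g$ is a point of continuity for every $Z\in L^2$. The lemma is the case in which the value at $g$ is zero.
\end{proof}

\end{document}
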